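\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\supp{\operatorname{supp}}
\def\dive{\operatorname{div}}
\def\vol{\operatorname{vol}}
\def\loc{\mathrm{loc}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title[Picard's theorem without exceptional values]{Picard's theorem without exceptional values for quasiregular maps into manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a non-constant quasiregular map from $\R^n$ to a closed manifold which is not a rational homology sphere omits no value and has no deficient value. We also show that a non-compact manifold with non-trivial intersection pairing receives no such map, whatever its metric. In particular, $\C P^2$ and $S^2\times S^2$ cease to be quasiregularly elliptic when one point is removed.
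\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}
A non-constant holomorphic map from the plane to a compact Riemann surface can miss two values if the surface is a sphere, and none if it is a torus. This paper is concerned with the corresponding question for quasiregular maps from $\R^n$ to a manifold. The definitions are given in section~\ref{quasi}. Throughout, $N$ is a connected, oriented Riemannian manifold without boundary, of dimension $n\geq2$. It need not be complete.

Rickman~\cite{Rickman80} proved that a non-constant $K$-quasiregular map from $\R^n$ to $S^n$ omits at most $q(n,K)$ values; see \cite{BPC,EL,KZ} for other proofs and extensions. For $n\geq 3$ every finite subset of $S^n$ is omitted by some such map, with $K$ depending on the set. This is due to Rickman~\cite{Rickman85} for $n=3$ and to Drasin and Pankka~\cite{DP} in general. Holopainen and Rickman~\cite{HR92,HR98} extended the upper bound to arbitrary targets: if there is a non-constant $K$-quasiregular map $\R^n\to N$, then the number of ends of $N$ is bounded in terms of $n$ and~$K$.

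A manifold which receives a non-constant quasiregular map from $\R^n$ is called \emph{quasiregularly elliptic}. The problem of determining these manifolds goes back to Gromov~\cite{Gromov} and Rickman~\cite{Rickman88}. For closed manifolds, the dimension of the real cohomology was bounded by Bonk and Heinonen~\cite{BH}, and the sharp bound $2^n$ was found by Prywes~\cite{Prywes}. Heikkil\"a and Pankka~\cite{HP} showed that the cohomology algebra embeds in the exterior algebra of~$\R^n$. Much less is known about non-compact manifolds; see~\cite{MP,PR}.

These results leave open which closed manifolds, apart from the sphere and its branched quotients, have Picard exceptional values. For example, $\C P^2$ and $S^2\times S^2$ are quasiregularly elliptic. To our knowledge, the best available statement about them is that at most $q(4,K)$ points can be omitted. We show that no point can be omitted. The obstruction is the following one.

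\begin{definition}\label{defI}
We say that $N$ has a \emph{non-trivial intersection pairing} if there exist $k\in\{1,\dots,n-1\}$ and smooth, closed, compactly supported forms $\alpha$ and $\beta$ of degrees $k$ and $n-k$ such that $\int_N\alpha\wedge\beta\neq0$.
\end{definition}

This condition does not involve the metric. It holds if $N$ contains two closed oriented submanifolds of positive, complementary dimensions with non-zero intersection number. By Poincar\'e duality, it holds for a closed manifold if and only if the manifold is not a rational homology sphere.

\begin{theorem}\label{thm1}
Suppose that $N$ has a non-trivial intersection pairing and let $f:\R^n\to N$ be quasiregular and non-constant. Then $N$ is compact and $f(\R^n)=N$.
\end{theorem}

Thus for a non-compact quasiregularly elliptic manifold the natural map $H^k_c(N;\R)\to H^k(N;\R)$ vanishes for $0<k<n$. The groups themselves need not vanish, since $S^k\times\R^{n-k}$ is quasiregularly elliptic.

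\begin{cor}\label{cor1}
Let $M$ be a closed, connected, oriented smooth manifold and let $F\subset M$ be finite and non-empty. If $M\setminus F$ is quasiregularly elliptic for some Riemannian metric, then the universal cover of $M$ is a closed rational homology sphere.
\end{cor}

Conversely, if $n\geq3$ and there is a non-constant quasiregular map $g:S^n\to M$, then $M\setminus F$ is quasiregularly elliptic for every finite set~$F$. One only has to compose $g$ with a Drasin--Pankka map omitting $g^{-1}(F)$.

Up to homeomorphism, the closed simply connected quasiregularly elliptic $4$-manifolds are $S^4$, the sums of at most three copies of $S^2\times S^2$, and the sums of at most three copies each of $\C P^2$ and $\overline{\C P^2}$; see~\cite{HP,PZ}. By Corollary~\ref{cor1}, only $S^4$ remains in this list after a point is removed.

\begin{cor}\label{cor2}
The total space of an oriented vector bundle of positive rank over a closed, connected, oriented manifold is not quasiregularly elliptic for any metric if the real Euler class of the bundle is non-zero.
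\end{cor}

This applies to the tangent bundle of $S^2$ and to the blow-up of $\C^2$ at a point.

To state a quantitative version of Theorem~\ref{thm1}, we fix a smooth non-negative $n$-form $\omega$ on $N$ with compact support and integral~$1$. If $N$ is closed, the usual choice is the normalized volume form. Let $B(r)$ be the open ball of radius $r$ about the origin. We denote by $n(r,y)$ the number of $y$-points of $f$ in $B(r)$, counted with multiplicity, and put
\[
A(r)=A(r,f):=\int_{B(r)}f^*\omega=\int_N n(r,\cdot)\,\omega .
\]

\begin{theorem}\label{thm2}
Let $N$ be closed and not a rational homology sphere, and let $f:\R^n\to N$ be quasiregular and non-constant. Then there exists a set $E\subset(0,\infty)$ of finite logarithmic measure such that
\[
\lim_{\substack{r\to\infty\\ r\notin E}}\ \inf_{y\in N}\frac{n(r,y)}{A(r)}=1 .
\]
\end{theorem}

For $n=2$ this belongs to Ahlfors's theory of covering surfaces~\cite{Ahlfors}. In higher dimensions, Mattila and Rickman~\cite{MR} proved equidistribution in the mean for all closed targets. For the sphere, Rickman's defect relation \cite[Chapter~V]{Rickman93} bounds the sum of the defects in terms of $n$ and~$K$. Theorem~\ref{thm2} says that for our targets all defects vanish, uniformly in~$y$.

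Building on~\cite{MR}, Bergweiler \cite[Theorem~3.2]{Bergweiler} showed that a quasiregular map $f:B(1)\to S^n$ which omits a given set of positive capacity satisfies $A(1/2)\leq C\,K_I(f)$. For our targets a single omitted point yields a bound.

\begin{theorem}\label{thm3}
Suppose that $N$ has a non-trivial intersection pairing and let $K\geq1$. Then there exists $C>0$ with the following property. If $f:B(1)\to N$ is $K$-quasiregular, and if $f$ is not surjective or $N$ is not compact, then $A(1/2,f)\leq C$.
\end{theorem}

All of the above will be deduced from the following local result, where $i(x,f)$ denotes the local index.

\begin{theorem}\label{thm4}
Suppose that $N$ has a non-trivial intersection pairing. Let $K\geq1$ and $\eps>0$, and let $\chi\geq 0$ be a continuous function with compact support in $B(1)$. Then there exists $C>0$ such that
\begin{equation}\label{local}
\sum_{x\in f^{-1}(y)}i(x,f)\chi(x)\geq\int_{B(1)}\chi\, f^*\omega-\eps A(1,f)-C
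\end{equation}
for every non-constant $K$-quasiregular map $f:B(1)\to N$ and every $y\in N$.
\end{theorem}

The starting point of the proof is the idea of~\cite{Bergweiler}. The amount by which counting functions differ from their average is controlled, in the sense of capacity, by the inner dilatation, and it becomes negligible once the covered volume is large. This argument does not see sets of capacity zero. To reach individual points we pull the counting function back by~$f$. Its logarithm then satisfies an energy bound in which the multiplicity of $f$ has cancelled. Such a bound gives uniform control on spheres in the domain, and the constancy of the degree spreads this control to all of~$N$.

The intersection pairing serves to identify the limit of this logarithm. Here we use weak limits of normalized pull-backs of forms, a device due to Prywes~\cite{Prywes} and developed further in~\cite{HP}. That cohomology forces limit measures to be absolutely continuous was shown in a dynamical setting by Kangasniemi~\cite{Kangasniemi}.

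Section~\ref{quasi} collects what we need about quasiregular maps and forms. The estimates for counting functions are proved in section~\ref{averages} and applied to sequences of maps in section~\ref{limits}. We prove Theorem~\ref{thm4} in section~\ref{proof4} and the other results in section~\ref{proof1}. Section~\ref{questions} records two questions that we do not answer.

\section{Quasiregular maps and differential forms}\label{quasi}
We write $B(a,r)$ for the open ball of radius $r$ about $a\in\R^n$, put $S(r):=\partial B(r)$ and denote Lebesgue measure by $|\cdot|$ or $dx$. Integration with respect to the volume form $\vol$ of $N$ is denoted by $dy$. Locally integrable $n$-forms are identified with signed measures.

Let $\Omega\subset\R^n$ be a domain. A continuous map $f:\Omega\to N$ which belongs to $W^{1,n}_\loc$ in local coordinates is \emph{quasiregular} if there are constants $K_O,K_I\geq 1$ such that
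\begin{equation}\label{dil}
|Df|^n\leq K_OJ_f\quad\text{and}\quad J_f\leq K_I\,\ell(Df)^n\quad\text{a.e.}
\end{equation}
Here $J_f$ is the Jacobian, and $|Df|$ and $\ell(Df)$ are the largest and smallest singular values of $Df$. The least such constants are the \emph{outer} and \emph{inner dilatation} $K_O(f)$ and $K_I(f)$. If both are at most~$K$, then $f$ is \emph{$K$-quasiregular}.

From now on all quasiregular maps are assumed to be non-constant. We use the following standard facts; see \cite[Chapters~I and~II]{Rickman93} and \cite[Chapter~14]{HKM}. They are local and thus hold for maps into manifolds. A quasiregular map is open and discrete, and it maps null sets to null sets. At almost every point it is differentiable with $J_f>0$ and $i(x,f)=1$. For a function $\psi$ on $\Omega$ we put
\[
f_*\psi(y):=\sum_{x\in f^{-1}(y)}i(x,f)\psi(x).
\]
If $\psi$ is continuous with compact support, then so is $f_*\psi$. For Borel functions $\psi$ on $\Omega$ and $g$ on $N$ we have
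\begin{equation}\label{area}
\int_\Omega\psi\,(g\circ f)\,J_f\,dx=\int_N g\,f_*\psi\,dy,
\end{equation}
provided both are non-negative or the left integrand is integrable. Finally, $d(f^*\tau)=f^*(d\tau)$ in the sense of distributions for every smooth form $\tau$ on~$N$. If $\tau$ has degree $k\geq1$, then \eqref{dil} gives
\begin{equation}\label{pull}
|f^*\tau|^{n/k}\leq K_O(f)\,\bigl(|\tau|^{n/k}\circ f\bigr)\,J_f\quad\text{a.e.}
\end{equation}

\begin{lemma}\label{minimum}
Let $f:\Omega\to N$ be quasiregular and $\overline{B(r)}\subset\Omega$. Let $\chi$ be continuous with compact support in $B(r)$ and $0\leq\chi\leq1$. Then
\[
n(r,y)\geq\min_{z\in f(S(r))}f_*\chi(z)\quad\text{for all }y\in N.
\]
\end{lemma}
\begin{proof}
We have $n(r,\cdot)\geq f_*\chi$ everywhere, so we may assume that $y\notin f(S(r))$. Near any point outside $f(S(r))$, the function $n(r,\cdot)$ agrees with $f_*\psi$ for a suitable continuous $\psi$ with compact support in $B(r)$. Being integer-valued, it is therefore constant on the component $W$ of $N\setminus f(S(r))$ that contains~$y$. Hence $n(r,y)\geq f_*\chi(z)$ for $z\in W$, and by continuity also for $z\in\partial W$. Since $N$ is connected, $\partial W$ is a non-empty subset of $f(S(r))$.
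\end{proof}

Iwaniec and Lutoborski \cite[Section~4]{IL} constructed, for a ball $B\subset\R^n$, $1<p<\infty$ and $k\geq1$, a bounded linear operator $T$ from the $k$-forms in $L^p(B)$ to the $(k-1)$-forms in $W^{1,p}(B)$ such that $dTa=a$ whenever $da=0$. We need two well-known consequences.

\begin{lemma}\label{wedge}
Let $1\leq k\leq n-1$, $p=n/k$ and $p'=n/(n-k)$.
\begin{itemize}
\item[(a)] Let $a_j$ and $b_j$ be closed forms on $\Omega$ of degrees $k$ and $n-k$. If $a_j\to a$ weakly in $L^p_\loc$ and $b_j\to b$ weakly in $L^{p'}_\loc$, then $a_j\wedge b_j\to a\wedge b$ in the sense of distributions.
\item[(b)] If $a\in L^p(\R^n)$ and $b\in L^{p'}(\R^n)$ are closed forms of degrees $k$ and $n-k$, then $\int_{\R^n}a\wedge b=0$.
\end{itemize}
\end{lemma}
\begin{proof}
For closed forms $a\in L^p(B)$ and $b\in L^{p'}(B)$ and for $\psi\in C_0^\infty(B)$ we have
\begin{equation}\label{parts}
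\int\psi\,a\wedge b=-\int d\psi\wedge Ta\wedge b .
\end{equation}
In (a) we have $Ta_j\to Ta$ strongly in $L^p(B)$ for each ball $B$ with closure in $\Omega$, by Rellich's theorem. So we may pass to the limit in~\eqref{parts}.

For (b) take $B=B(2R)$ and $0\leq\psi\leq1$ with $\psi=1$ on $B(R)$ and $|\nabla\psi|\leq2/R$. By scaling we may choose $T$ such that $\|Ta\|_{L^p(B)}\leq CR\|a\|_p$, with $C$ independent of~$R$. The right side of \eqref{parts} is then bounded by a constant multiple of $\|a\|_p\|b\|_{L^{p'}(\R^n\setminus B(R))}$, which tends to $0$ as $R\to\infty$.
\end{proof}

\section{Averages of counting functions}\label{averages}
No assumption on the topology of $N$ is made in this section. The first lemma is a differential form of the estimates in \cite[Section~3]{MR} and \cite[Section~3]{Bergweiler}. As there, the bound is linear in $K_I(f)$ and does not depend on the multiplicity of~$f$.

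\begin{lemma}\label{energy}
Let $f:\Omega\to N$ be quasiregular, let $\varphi\in C_0^\infty(\Omega)$ be non-negative and put $w:=f_*(\varphi^n)$. Then $w^{1/n}\in W^{1,n}(N)$ and
\[
\int_N\bigl|\nabla (w^{1/n})\bigr|^n\,dy\leq K_I(f)\int_\Omega|\nabla\varphi|^n\,dx .
\]
\end{lemma}
\begin{proof}
For almost every $y\in N$, all preimages of $y$ have local index $1$ and are points of differentiability with $J_f>0$. For such $y$ put
\[
G(y):=\Biggl(\sum_{x\in f^{-1}(y)}\frac{|\nabla\varphi(x)|^n}{\ell(Df(x))^n}\Biggr)^{1/n},
\qquad
V(y):=\sum_{x\in f^{-1}(y)}\bigl(Df(x)^{-1}\bigr)^{t}\,\nabla(\varphi^n)(x),
\]
where $t$ denotes the adjoint. By \eqref{area} and \eqref{dil},
\[
\int_NG^n\,dy=\int_\Omega\frac{|\nabla\varphi|^n}{\ell(Df)^n}J_f\,dx\leq K_I(f)\int_\Omega|\nabla\varphi|^n\,dx .
\]
H\"older's inequality for sums gives $|V|\leq n\,w^{(n-1)/n}G$.

Let $X$ be a smooth vector field on $N$ with compact support and let $\tau:=\iota_X\!\vol$, so that $d\tau=(\dive X)\vol$. Using \eqref{area} twice we find that
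\[
\begin{aligned}
\int_Nw\dive X\,dy&=\int_\Omega\varphi^nf^*(d\tau)=-\int_\Omega d(\varphi^n)\wedge f^*\tau\\
&=-\int_\Omega\bigl\langle\nabla(\varphi^n),Df^{-1}(X\circ f)\bigr\rangle J_f\,dx=-\int_N\langle V,X\rangle\,dy .
\end{aligned}
\]
Thus $V$ is the weak gradient of~$w$. Hence $|\nabla(w+\delta)^{1/n}|\leq G$ for all $\delta>0$, and the conclusion follows as $\delta\to0$.
\end{proof}

\begin{lemma}\label{mean}
Let $f_j:\Omega\to N$ be $K$-quasiregular, let $\varphi_j\in C_0^\infty(\Omega)$ be non-negative and let $M_j>0$. Suppose that
\[
\frac1{M_j}\int_\Omega|\nabla\varphi_j|^n\,dx\to0
\quad\text{and}\quad
\frac1{M_j}\int_\Omega\varphi_j^n\,f_j^*\omega\to m<\infty .
\]
Then $M_j^{-1}(f_j)_*(\varphi_j^n)\to m$ in $L^1_\loc(N)$.
\end{lemma}
\begin{proof}
Put $u_j:=\bigl(M_j^{-1}(f_j)_*(\varphi_j^n)\bigr)^{1/n}$. Every compact subset of $N$ lies in a connected, relatively compact, smooth domain $D$ containing $\supp\omega$. Let $c_j$ be the mean value of $u_j$ on~$D$. By Lemma~\ref{energy} and the Poincar\'e inequality, $u_j-c_j\to0$ in $L^n(D)$. By \eqref{area} we have $\int u_j^n\,\omega\to m$. Since $\omega$ is a probability measure with bounded density, $c_j\to m^{1/n}$. Thus $u_j^n\to m$ in $L^1(D)$.
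\end{proof}

We now return to the domain of~$f$. Pulling back an energy integral costs a factor given by the multiplicity, which is~$w$. Taking the logarithm gains exactly this factor.

\begin{lemma}\label{log}
Let $f$, $\varphi$ and $w$ be as in Lemma~\ref{energy} and put $U:=\{x:\varphi(x)>0\}$. Then $h:=\log(w\circ f)$ is continuous in $U$, belongs to $W^{1,n}_\loc(U)$ and satisfies
\[
\int_U\varphi^n|\nabla h|^n\,dx\leq n^nK_O(f)K_I(f)\int_\Omega|\nabla\varphi|^n\,dx .
\]
\end{lemma}
\begin{proof}
Continuity follows since $w\circ f\geq\varphi^n$. Let $U'$ be an open set with compact closure in~$U$. Then $f(\overline{U'})$ is a compact subset of $\{w>0\}$. By Lemma~\ref{energy} there are smooth functions $g_i$ converging to $\log w$ uniformly and in $W^{1,n}$ on a neighborhood of $f(\overline{U'})$. By \eqref{dil} and~\eqref{area},
\[
\int_{U'}\varphi^n|\nabla(g_i\circ f)|^n\,dx\leq K_O(f)\int_{f(U')}w\,|\nabla g_i|^n\,dy .
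\]
The integral on the right tends to
\[
\int_{f(U')}w\,|\nabla\log w|^n\,dy=n^n\int_{f(U')}\bigl|\nabla(w^{1/n})\bigr|^n\,dy .
\]
Since $g_i\circ f\to h$ uniformly on $U'$ and $\inf_{U'}\varphi>0$, we obtain $h\in W^{1,n}(U')$. The estimate follows from weak lower semicontinuity and Lemma~\ref{energy}, by letting $U'$ exhaust~$U$.
\end{proof}

\section{Limit measures}\label{limits}
From now on $N$ has a non-trivial intersection pairing. We fix $k$, $\alpha$ and $\beta$ as in Definition~\ref{defI}, normalized by $\int_N\alpha\wedge\beta=1$, and put $p:=n/k$ and $p':=n/(n-k)$.

Let $f_j:\Omega\to N$ be $K$-quasiregular and let $M_j\to\infty$. We say that $(f_j,M_j)$ has the \emph{limit measure} $\mu$ if $\mu$ is a Radon measure on $\Omega$ and $M_j^{-1}f_j^*\omega\to\mu$ vaguely, that is, when tested against continuous functions of compact support. In this case Lemma~\ref{mean} yields
\begin{equation}\label{L1}
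\frac1{M_j}(f_j)_*(\varphi^n)\to\int_\Omega\varphi^n\,d\mu\quad\text{in }L^1_\loc(N)
\end{equation}
for every non-negative $\varphi\in C_0^\infty(\Omega)$. We put
\[
a_j:=M_j^{-1/p}f_j^*\alpha\quad\text{and}\quad b_j:=M_j^{-1/p'}f_j^*\beta .
\]
The next lemma is the argument of \cite{HP,Prywes}, applied to forms with compact support.

\begin{lemma}\label{ac}
Suppose that $(f_j,M_j)$ has the limit measure~$\mu$. Then, along a subsequence, $a_j\to a$ weakly in $L^p_\loc(\Omega)$ and $b_j\to b$ weakly in $L^{p'}_\loc(\Omega)$, and $\mu=a\wedge b$. In particular, $\mu$ is absolutely continuous.
\end{lemma}
\begin{proof}
Let $\varphi\in C^\infty_0(\Omega)$ be non-negative and put $w_j:=(f_j)_*(\varphi^n)$. By \eqref{pull} and \eqref{area},
\[
\int_\Omega\varphi^n|a_j|^p\,dx\leq K\int_N\frac{w_j}{M_j}|\alpha|^p\,dy .
\]
The right side is bounded by \eqref{L1}, because $\alpha$ has compact support. The same argument applies to~$b_j$. So weak limits $a$ and $b$ exist along a subsequence. By Lemma~\ref{wedge}(a), \eqref{area} and~\eqref{L1},
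\[
\int_\Omega\varphi^n\,a\wedge b=\lim_{j\to\infty}\int_N\frac{w_j}{M_j}\,\alpha\wedge\beta=\int_\Omega\varphi^n\,d\mu .
\]
Every non-negative continuous function with compact support is a uniform limit of functions $\varphi^n$ supported in a fixed compact subset of~$\Omega$. Hence $\mu=a\wedge b$.
\end{proof}

Absolute continuity will allow us to reduce, by rescaling, to the case that $\mu$ is Lebesgue measure. The following two lemmas deal with this case.

\begin{lemma}\label{zero}
Let $\Omega=B(2)$ and suppose that the limit measure of $(f_j,M_j)$ is Lebesgue measure. Let $\varphi\in C_0^\infty(B(2))$ be non-negative, with $\varphi\geq1$ on $B(3/2)$. Put $m:=\int\varphi^n\,dx$, $w_j:=(f_j)_*(\varphi^n)$ and
\[
g_j:=\min\left\{1,\left|\log\frac{w_j\circ f_j}{mM_j}\right|\right\}\quad\text{on }B(3/2).
\]
Then the $g_j$ are continuous, form a bounded sequence in $W^{1,n}(B(3/2))$, and tend to $0$ in $L^n(B(3/2))$.
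\end{lemma}
\begin{proof}
The first two claims follow from Lemma~\ref{log}. By Rellich's theorem and Lemma~\ref{ac}, every subsequence has a further subsequence along which $g_j\to g$ in $L^n(B(3/2))$ and almost everywhere, and $a_j\to a$ weakly in $L^p(B(3/2))$. Moreover, $a\wedge b=dx$ for some form $b$, so that $a\neq0$ almost everywhere. It suffices to show that $g=0$.

For $t>0$ we have $t\min\{1,|\log t|\}\leq e\,|t-1|$. Together with $g_j^p\leq g_j$, \eqref{pull} and \eqref{area} this yields
\[
\begin{aligned}
\int_{B(3/2)}|g_ja_j|^p\,dx
&\leq K\int_{\{w_j>0\}}\frac{w_j}{M_j}\min\left\{1,\left|\log\frac{w_j}{mM_j}\right|\right\}|\alpha|^p\,dy\\
&\leq eK\int_N\left|\frac{w_j}{M_j}-m\right||\alpha|^p\,dy .
\end{aligned}
\]
The right side tends to $0$ by~\eqref{L1}. On the other hand, $g_j\to g$ boundedly almost everywhere, and thus $g_ja_j\to ga$ weakly in $L^p(B(3/2))$. Hence $ga=0$, and so $g=0$ almost everywhere.
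\end{proof}

We write $n_j(r,y)$ for the counting function of~$f_j$.

\begin{lemma}\label{uniform}
Let $\Omega=B(2)$ and suppose that the limit measure of $(f_j,M_j)$ is Lebesgue measure. Then, for $1<\rho<3/2$,
\[
\liminf_{j\to\infty}\ \inf_{y\in N}\frac{n_j(\rho,y)}{M_j}\geq|B(1)| .
\]
\end{lemma}
\begin{proof}
Let $\chi\in C_0^\infty(B(1))$ with $0\leq\chi\leq1$. Choose a non-negative function $\varphi_0\in C_0^\infty(B(2))$ with $\varphi_0=1$ on $B(3/2)$ and put $\varphi_1:=(\varphi_0^n+\chi)^{1/n}$. Then $\varphi_1$ is smooth, and Lemma~\ref{zero} applies to both $\varphi_0$ and~$\varphi_1$. Let $\gamma_j$ be the sum of the two resulting functions~$g_j$.

By Fubini's theorem there exists $r_j\in(1,\rho)$ such that the restriction of $\gamma_j$ to $S(r_j)$ is in $W^{1,n}(S(r_j))$ and
\[
\int_{S(r_j)}|\nabla\gamma_j|^n\leq\frac{3}{\rho-1}\int_{B(3/2)}|\nabla\gamma_j|^n,
\qquad
\int_{S(r_j)}\gamma_j^n\leq\frac{3}{\rho-1}\int_{B(3/2)}\gamma_j^n .
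\]
The spheres have dimension $n-1$. By Morrey's inequality, the first estimate implies that these restrictions are H\"older continuous with exponent $1/n$, uniformly in~$j$. The second estimate then implies that $\max_{S(r_j)}\gamma_j\to0$.

This means that, for $i=0$ and $i=1$,
\[
\max_{z\in f_j(S(r_j))}\left|\frac{(f_j)_*(\varphi_i^n)(z)}{M_j}-\int\varphi_i^n\,dx\right|\to0 .
\]
Since $\chi=\varphi_1^n-\varphi_0^n$, subtraction gives
\[
\min_{z\in f_j(S(r_j))}\frac{(f_j)_*\chi(z)}{M_j}\to\int\chi\,dx .
\]
By Lemma~\ref{minimum}, the left side is a lower bound for $n_j(r_j,y)/M_j$, and thus for $n_j(\rho,y)/M_j$, for all $y\in N$. The conclusion follows since $\int\chi\,dx$ can be taken arbitrarily close to $|B(1)|$.
\end{proof}

\section{Proof of Theorem~\ref{thm4}}\label{proof4}
Suppose that the theorem is false. Then there are $K$-quasiregular maps $f_j:B(1)\to N$ and points $y_j\in N$ such that $M_j:=A(1,f_j)$ is finite and
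\begin{equation}\label{contra}
(f_j)_*\chi(y_j)<\int\chi\,f_j^*\omega-\eps M_j-j .
\end{equation}
As the left side is non-negative, $M_j\max\chi\geq j$ and thus $M_j\to\infty$. The measures $M_j^{-1}f_j^*\omega$ have total mass~$1$. Passing to a subsequence, we may assume that $(f_j,M_j)$ has a limit measure~$\mu$. By Lemma~\ref{ac} we have $d\mu=P\,dx$ with an integrable function $P\geq0$. Put
\[
\nu_j:=\frac1{M_j}\sum_{x\in f_j^{-1}(y_j)}i(x,f_j)\,\delta_x
\quad\text{and}\quad U:=\{x:\chi(x)>0\},
\]
where $\delta_x$ is the Dirac measure at~$x$. By \eqref{contra}, the measures $\nu_j$ are uniformly bounded on compact subsets of~$U$. So we may assume that they converge vaguely on $U$ to a Radon measure~$\nu$. Then
\begin{equation}\label{deficit}
\int_U\chi\,d\nu\leq\liminf_{j\to\infty}\int\chi\,d\nu_j\leq\int_U\chi P\,dx-\eps .
\end{equation}
Let $Q$ be the density of the absolutely continuous part of~$\nu$. We show that $Q\geq P$ almost everywhere in~$U$, which contradicts~\eqref{deficit}.

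Almost every $x_0\in U$ is a Lebesgue point of $P$ and satisfies
\[
\lim_{t\to0}\frac{\nu\bigl(\overline{B(x_0,t)}\bigr)}{|B(t)|}=Q(x_0)<\infty .
\]
Fix such a point with $P(x_0)>0$, and fix $\rho\in(1,3/2)$. Let $t_i\to0$, with $t_i>0$ and $\overline{B(x_0,2t_i)}\subset U$, and put
\[
F_{i,j}(z):=f_j(x_0+t_iz)\quad\text{for }z\in B(2),\qquad L_{i,j}:=P(x_0)\,t_i^nM_j .
\]
The maps $F_{i,j}$ are $K$-quasiregular. For fixed $i$ and $j\to\infty$ we have $L_{i,j}\to\infty$ and
\[
\frac{F_{i,j}^*\omega}{L_{i,j}}\to\frac{P(x_0+t_iz)}{P(x_0)}\,dz
\]
vaguely on $B(2)$. As $i\to\infty$, the densities on the right tend to $1$ in $L^1(B(2))$. By a diagonal argument with a countable family of test functions, we can choose $j(i)$ so large that $L_{i,j(i)}\to\infty$ and that the limit measure of $(F_{i,j(i)},L_{i,j(i)})$ is Lebesgue measure. Since $\nu_j\to\nu$ vaguely, we can also achieve that
\[
\nu_{j(i)}\bigl(B(x_0,\rho t_i)\bigr)\leq\nu\bigl(\overline{B(x_0,\rho t_i)}\bigr)+t_i^{n+1}.
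\]
The number of $y_{j(i)}$-points of $F_{i,j(i)}$ in $B(\rho)$, counted with multiplicity, equals $M_{j(i)}\nu_{j(i)}(B(x_0,\rho t_i))$. Lemma~\ref{uniform} therefore gives
\[
|B(1)|\leq\liminf_{i\to\infty}\frac{\nu_{j(i)}\bigl(B(x_0,\rho t_i)\bigr)}{P(x_0)\,t_i^n}\leq\frac{Q(x_0)}{P(x_0)}\,\rho^n|B(1)| .
\]
Letting $\rho\to1$ we obtain $Q(x_0)\geq P(x_0)$.\qed

\section{Proof of Theorems~\ref{thm1}--\ref{thm3} and the corollaries}\label{proof1}
For a ball $B$ in the domain of $f$ we write $A(B):=\int_Bf^*\omega$.

\begin{proof}[Proof of Theorem~\ref{thm3}]
We use a standard absorption argument; cf.~\cite{Simon}. There exists $L$ depending only on $n$ such that every ball $B(x,\rho/2)$ can be covered by $L$ balls $B(x_i,\rho/8)$ with $x_i\in B(x,\rho/2)$. Put $\eps:=2^{-n-1}/L$, choose a continuous function $\chi\geq 0$ with compact support in $B(1)$ and $\chi=1$ on $B(1/2)$, and let $C$ be the constant from Theorem~\ref{thm4}.

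By hypothesis, $f$ maps no compact subset of $B(1)$ onto~$N$. Given a ball $B(x,\rho)\subset B(1)$, we may thus apply \eqref{local} to the map $z\mapsto f(x+\rho z)$ and a point $y$ for which the left side vanishes. This gives
\begin{equation}\label{absorb}
A(B(x,\rho/2))\leq\eps A(B(x,\rho))+C .
\end{equation}
Fix $s<1$. Then
\[
\Lambda:=\sup\{\rho^nA(B(x,\rho/2)):B(x,\rho)\subset B(s)\}<\infty .
\]
If $B(x,\rho)\subset B(s)$ and the $x_i$ are as above, then $B(x_i,\rho/2)\subset B(s)$. Hence \eqref{absorb} yields
\[
A(B(x_i,\rho/8))\leq\eps A(B(x_i,\rho/4))+C\leq\eps(2/\rho)^n\Lambda+C .
\]
Summing over $i$ we find that $\Lambda\leq L(2^n\eps\Lambda+C)=\Lambda/2+LC$. Thus $s^nA(s/2)\leq\Lambda\leq2LC$, and the conclusion follows as $s\to1$.
\end{proof}

For closed manifolds the next lemma is contained in a growth estimate of Bonk and Heinonen~\cite{BH}.

\begin{lemma}\label{infinite}
If $N$ has a non-trivial intersection pairing and $f:\R^n\to N$ is quasiregular and non-constant, then $A(r)\to\infty$ as $r\to\infty$.
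\end{lemma}
\begin{proof}
Suppose that $m:=\int_{\R^n}f^*\omega<\infty$. Smoothing logarithmic cut-off functions, we obtain $\varphi_j\in C_0^\infty(\R^n)$ with $0\leq\varphi_j\leq1$, $\varphi_j\to1$ pointwise and $\int|\nabla\varphi_j|^n\,dx\to0$. Lemma~\ref{mean}, with $f_j=f$ and $M_j=1$, shows that $f_*(\varphi_j^n)\to m$ in $L^1_\loc(N)$. As $f_*(\varphi_j^n)\to f_*1$ pointwise, we have $f_*1=m$ almost everywhere. Since $f$ is open, $m>0$.

By \eqref{pull} and \eqref{area} we now have $f^*\alpha\in L^p(\R^n)$ and $f^*\beta\in L^{p'}(\R^n)$, and
\[
\int_{\R^n}f^*\alpha\wedge f^*\beta=m\int_N\alpha\wedge\beta=m .
\]
This contradicts Lemma~\ref{wedge}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that $N$ is not compact or that $f$ is not surjective. Then Theorem~\ref{thm3} applies to the maps $z\mapsto f(2rz)$ and shows that $A(r)$ is bounded. This contradicts Lemma~\ref{infinite}.
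\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Put $\Gamma:=n^{-1}\Z^n$ and choose a continuous function $\chi\geq0$ with compact support in $B(1)$ such that $\sum_{z\in\Gamma}\chi(x-z)=1$ for all $x\in\R^n$. Let $\eps>0$ and let $C$ be the corresponding constant from Theorem~\ref{thm4}.

For $0<t<r/2$ let $Z:=\{z\in t\Gamma:|z|\leq r-t\}$. The sum $\sum_{z\in Z}\chi((x-z)/t)$ is at most~$1$, equals $1$ on $B(r-2t)$ and vanishes outside $B(r)$. There exists $L$ depending only on $n$ such that $Z$ has at most $L(r/t)^n$ elements and no point lies in more than $L$ of the balls $B(z,t)$ with $z\in Z$. Applying \eqref{local} to the maps $x\mapsto f(z+tx)$ and summing over $z\in Z$, we obtain
\begin{equation}\label{sum}
n(r,y)\geq A(r-2t)-\eps LA(r)-CL(r/t)^n\quad\text{for all }y\in N.
\end{equation}

It remains to choose $t$, which we do as in Borel's growth lemma. The function $A$ is continuous and non-decreasing, with $A(r)\to0$ as $r\to0$. By Lemma~\ref{infinite} there are radii $r_2<r_3<\dots$ tending to $\infty$ such that $A(r_l)=l^{4n}$. The set
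\[
E:=\bigcup_{l=2}^\infty\left[r_l,\frac{r_l}{1-l^{-2}}\right]
\]
has finite logarithmic measure and does not depend on~$\eps$. Let $r\in[r_l,r_{l+1})\setminus E$ and put $t:=r/(2l^2)$. Then $r-2t\geq r_l$ and $l^{4n}\leq A(r)\leq(l+1)^{4n}$. Thus \eqref{sum} gives
\[
\inf_{y\in N}\frac{n(r,y)}{A(r)}\geq\left(\frac l{l+1}\right)^{4n}-\eps L-\frac{2^nCL}{l^{2n}} .
\]
Since $\eps$ was arbitrary, the lower limit of the left side as $r\to\infty$, $r\notin E$, is at least~$1$. On the other hand, the left side is at most $1$ because $A(r)$ is an average of $n(r,\cdot)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $\pi:\widetilde M\to M$ be the universal covering and give $N:=\widetilde M\setminus\pi^{-1}(F)$ the metric lifted from $M\setminus F$. A quasiregular map $\R^n\to M\setminus F$ lifts to~$N$, so $N$ is quasiregularly elliptic. By the theorem of Holopainen and Rickman stated in the introduction, $N$ has only finitely many ends. Hence $\pi^{-1}(F)$ is finite and $\widetilde M$ is closed.

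If $\widetilde M$ is not a rational homology sphere, then it carries closed forms $\alpha$ and $\beta$ of positive degrees with $\int\alpha\wedge\beta\neq0$. By the Poincar\'e lemma we can subtract exact forms so that $\alpha$ and $\beta$ vanish near $\pi^{-1}(F)$. Then the non-compact manifold $N$ has a non-trivial intersection pairing, contradicting Theorem~\ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Let $\pi:N\to Y$ be the bundle, $e$ its Euler class and $\alpha$ a compactly supported form representing its Thom class. By Poincar\'e duality there is a closed form $\eta$ on $Y$ with $\int_Ye\wedge\eta\neq0$. The form $\beta:=\alpha\wedge\pi^*\eta$ is closed and has compact support and positive degree. Since $\alpha$ restricts to $e$ on the zero section,
\[
\int_N\alpha\wedge\beta=\pm\int_Ye\wedge\eta\neq0 .
\]
As $N$ is not compact, the conclusion follows from Theorem~\ref{thm1}.
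\end{proof}

\section{Two questions that are not treated here}\label{questions}
We have not proved the converse of Corollary~\ref{cor1} in general. By the remark following that corollary, it holds for $n\geq3$ whenever $M$ is the image of $S^n$ under a quasiregular map, and so for all oriented spherical space forms.

We also do not know whether the bound of Bonk and Heinonen extends to non-compact manifolds, that is, whether the existence of a non-constant $K$-quasiregular map $\R^n\to N$ bounds $\dim H^*(N;\R)$ in terms of $n$ and~$K$. Theorem~\ref{thm1} shows that the classes of positive degree which can be represented with compact support contribute nothing. Thus only the cohomology of the ends remains to be estimated.

\begin{thebibliography}{99}
\bibitem{Ahlfors}
Lars Ahlfors,
Zur Theorie der \"Uberlagerungsfl\"achen.
Acta Math. 65 (1935), 157--194.
\bibitem{Bergweiler}
Walter Bergweiler,
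Fatou-Julia theory for non-uniformly quasiregular maps.
Ergodic Theory Dynam. Systems 33 (2013), 1--23.
\bibitem{BH}
Mario Bonk and Juha Heinonen,
Quasiregular mappings and cohomology.
Acta Math. 186 (2001), 219--238.
\bibitem{BPC}
Mario Bonk and Pietro Poggi-Corradini,
The Rickman--Picard theorem.
Ann. Acad. Sci. Fenn. Math. 44 (2019), 615--633.
\bibitem{DP}
David Drasin and Pekka Pankka,
Sharpness of Rickman's Picard theorem in all dimensions.
Acta Math. 214 (2015), 209--306.
\bibitem{EL}
Alexandre Eremenko and John L. Lewis,
Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings.
Ann. Acad. Sci. Fenn. Ser. A I Math. 16 (1991), 361--375.
\bibitem{Gromov}
Mikhael Gromov,
Hyperbolic manifolds, groups and actions.
In ``Riemann surfaces and related topics'', Ann. of Math. Stud. 97, Princeton University Press, 1981, 183--213.
\bibitem{HP}
Susanna Heikkil\"a and Pekka Pankka,
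De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean.
Ann. of Math. (2) 201 (2025), 459--488.
\bibitem{HKM}
Juha Heinonen, Tero Kilpel\"ainen and Olli Martio,
Nonlinear Potential Theory of Degenerate Elliptic Equations.
Oxford University Press, New York, 1993.
\bibitem{HR92}
Ilkka Holopainen and Seppo Rickman,
A Picard type theorem for quasiregular mappings of $\R^n$ into $n$-manifolds with many ends.
Rev. Mat. Iberoamericana 8 (1992), 131--148.
\bibitem{HR98}
Ilkka Holopainen and Seppo Rickman,
Ricci curvature, Harnack functions, and Picard type theorems for quasiregular mappings.
In ``Analysis and topology'', World Scientific, 1998, 315--326.
\bibitem{IL}
Tadeusz Iwaniec and Adam Lutoborski,
Integral estimates for null Lagrangians.
Arch. Rational Mech. Anal. 125 (1993), 25--79.
\bibitem{Kangasniemi}
Ilmari Kangasniemi,
Sharp cohomological bound for uniformly quasiregularly elliptic manifolds.
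Amer. J. Math. 143 (2021), 1079--1113.
\bibitem{KZ}
Ilmari Kangasniemi and Yizhe Zhu,
The Great Picard theorem for quasiregular values.
Preprint, arXiv: 2610.27976.
\bibitem{MP}
Fedor Manin and Eden Prywes,
Elliptic and quasiregularly elliptic manifolds.
Preprint, 2024.
\bibitem{MR}
Pertti Mattila and Seppo Rickman,
Averages of the counting function of a quasiregular mapping.
Acta Math. 143 (1979), 273--305.
\bibitem{PR}
Pekka Pankka and Kai Rajala,
Quasiregularly elliptic link complements.
Geom. Dedicata 154 (2011), 1--11.
\bibitem{PZ}
Riccardo Piergallini and Daniele Zuddas,
Branched coverings of $\C P^2$ and other basic $4$-manifolds.
Bull. Lond. Math. Soc. 53 (2021), 825--842.
\bibitem{Prywes}
Eden Prywes,
A bound on the cohomology of quasiregularly elliptic manifolds.
Ann. of Math. (2) 189 (2019), 863--883.
\bibitem{Rickman80}
Seppo Rickman,
On the number of omitted values of entire quasiregular mappings.
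J. Analyse Math. 37 (1980), 100--117.
\bibitem{Rickman85}
Seppo Rickman,
The analogue of Picard's theorem for quasiregular mappings in dimension three.
Acta Math. 154 (1985), 195--242.
\bibitem{Rickman88}
Seppo Rickman,
Existence of quasiregular mappings.
In ``Holomorphic functions and moduli I'', Math. Sci. Res. Inst. Publ. 10, Springer-Verlag, New York, 1988, 179--185.
\bibitem{Rickman93}
Seppo Rickman,
Quasiregular Mappings.
Springer-Verlag, Berlin, 1993.
\bibitem{Simon}
Leon Simon,
Schauder estimates by scaling.
Calc. Var. Partial Differential Equations 5 (1997), 391--407.
\end{thebibliography}
\end{document}
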